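\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage[british]{babel}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage{a4wide}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem*{cor*}{Corollary}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{theoremC}{Theorem C}
\newtheorem*{corollaryD}{Corollary D}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\vv}{\mathbf{v}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\graph}{graph}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Id}{Id}
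\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}

\begin{document}
\title[Graphs of trigonometric series with sparse spectrum]{On the dimension of the graphs of trigonometric series with additively sparse spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the Hausdorff dimension of the graph of a deterministic trigonometric series
\[
f(x)=\sum_{\xi\in\Lambda}a_\xi e^{2\pi i\xi x}
\]
without any gap condition or self-similarity. Suppose that, for each $q$, boundedly many non-degenerate sums of $q$ frequencies fall into any unit interval. We prove that if $\sum_{|\xi|\ge R}|a_\xi|^2\asymp R^{-2\alpha}$ with $0<\alpha<1$, then the graph has dimension $2-\alpha$, whatever the individual coefficients and phases. Thus the formula known for Gaussian series holds for every series of this kind. The spectrum may have any subpolynomial growth, or be a semigroup generated by finitely many real algebraic numbers larger than $1$, such as $\{2^m3^n\}$. The formula for the Weierstrass function with an arbitrary real base and arbitrary phases is a special case.
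\end{abstract}

\maketitle

\section{Introduction and statements}

We consider the graphs of real trigonometric series
\begin{equation}\label{f}
f(x)=\sum_{\xi\in\Lambda}a_\xi\, e(\xi x),\qquad e(x)=e^{2\pi ix},
\end{equation}
where $\Lambda=-\Lambda$ is a countable subset of $\R\setminus\{0\}$, $a_{-\xi}=\overline{a_\xi}$ and $0<\sum|a_\xi|^2<\infty$. The mean size of the increments of $f$ at scale $r$ is measured by
\[
\sigma(r)=\Big(\sum_{\xi\in\Lambda}|a_\xi|^2\min(1,|\xi|r)^2\Big)^{1/2}.
\]
When $\sigma(r)$ is of order $r^\alpha$ with $0<\alpha<1$, the expected dimension of the graph is $2-\alpha$. The best known instance is the Weierstrass function $\sum_{n\ge0}b^{-\alpha n}\cos(2\pi b^nx)$, for which this value was proposed by Mandelbrot \cite{Ma} in 1977.

For random functions the formula is classical. Orey \cite{Or} proved it in 1970 for stationary Gaussian processes, and Gaussian Fourier series are treated in Kahane's book \cite{Ka}. Hunt \cite{Hu} obtained it for the Weierstrass function with independent random phases. These results hold almost surely and give no information on a particular series.

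The deterministic theory began with Besicovitch and Ursell \cite{BU}, who considered frequencies whose consecutive ratios tend to infinity (see \cite{Ba} for a complete treatment of that case). For geometric frequencies $b^n$, Ledrappier \cite{Le} introduced methods of smooth ergodic theory. Combining them with transversality, Bara\'nski, B\'ar\'any and Romanowska \cite{BBR} confirmed Mandelbrot's value for each integer $b$ on an explicit range of parameters, and Shen \cite{Sh} removed the restriction on the range. For sums $\sum b^{-\alpha n}\phi(b^nx)$ with integer $b$, Ren and Shen \cite{RS} showed that if $\phi$ is periodic and analytic, then the formula holds unless the sum is analytic. Li, Pan, Tong and Xu \cite{LPTX} obtained the analogue for $\phi$ of class $C^r$, $r>1$. Real bases were settled very recently, by Iuzhakov for the cosine with arbitrary phases (see the account in \cite[Section~1]{Liu1}) and by Liu \cite{Liu1} for analytic $\phi$. Liu \cite{Liu2} also found the Assouad dimension.

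In all these deterministic results, either the scales are widely separated or one periodic profile is repeated along a geometric progression. In the second case the proofs rest on the dynamics of multiplication by $b$. They do not apply to a series as simple as
\[
\sum_{m,n\ge0}(2^m3^n)^{-\alpha}\cos(2\pi\, 2^m3^nx),
\]
in which the ratios of consecutive frequencies tend to $1$, and still less to series with irregular coefficients.

In this paper we show that neither randomness, gaps nor self-similarity are needed. It is enough that the frequencies satisfy few additive relations.

\begin{definition}
A tuple of real numbers is \emph{non-degenerate} if none of its non-empty subsums vanishes. The set $\Lambda$ is \emph{additively sparse} if for every $q\ge1$,
\[
N_q=\sup_{u\in\R}\#\big\{(\xi_1,\dots,\xi_q)\in\Lambda^q\text{ non-degenerate}:\ |\xi_1+\dots+\xi_q-u|\le1\big\}<\infty.
\]
A set $S\subset(0,\infty)$ is additively sparse if $S\cup(-S)$ is.
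\end{definition}

Bounds of this type on the number of representations are the standard way of producing $\Lambda(p)$ sets, see Rudin \cite{Ru}. We assume nothing about the growth of $N_q$. Our only hypothesis on the coefficients keeps $\sigma$ away from the two extreme exponents $0$ and $1$.

\begin{definition}
The series \eqref{f} is \emph{regular} if there are $0<\alpha_1\le\alpha_2<1$ and $C>0$ such that
\begin{equation}\label{reg}
C^{-1}u^{\alpha_2}\le\frac{\sigma(ur)}{\sigma(r)}\le Cu^{\alpha_1}\qquad\text{for } u,r\in(0,1].
\end{equation}
\end{definition}

We write $\dim_H$, $\underline\dim_B$ and $\dim_B$ for the Hausdorff, lower box and box dimension. Our main result is the following.

\begin{theoremA}
Let $f$ be a regular series with additively sparse spectrum, and let
\[
\alpha=\limsup_{r\to0}\frac{\log\sigma(r)}{\log r}.
\]
Then the series converges absolutely, and on every bounded interval $I$ of positive length
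\[
\dim_H\graph f|_I=\underline\dim_B\graph f|_I=2-\alpha .
\]
If the upper limit is a limit, then the box dimension exists. Moreover, $\dim_H\graph f|_E=2-\alpha$ and $\dim_Hf(E)=1$ for every set $E\subset\R$ of positive Lebesgue measure.
\end{theoremA}

Since $\sigma(r)^2=\int_0^12v\sum_{|\xi|\ge v/r}|a_\xi|^2\,dv$, we obtain a deterministic counterpart of Orey's theorem.

\begin{cor*}
If $\Lambda$ is additively sparse, $0<\alpha<1$ and
\begin{equation}\label{tail}
\sum_{|\xi|\ge R}|a_\xi|^2\asymp R^{-2\alpha}\qquad\text{for }R\ge1,
\end{equation}
then $\dim_H\graph f|_I=\dim_B\graph f|_I=2-\alpha$.
\end{cor*}

The next theorem describes the extent of the class of spectra. Its first two parts are deduced from known results on unit equations.

\begin{theoremB}
\begin{enumerate}
\item[(a)] Every multiplicative semigroup generated by finitely many real algebraic numbers larger than $1$ is additively sparse.
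\item[(b)] The set $\{b^n:n\ge0\}$ is additively sparse for every real $b>1$.
\item[(c)] For any positive integers $M_j$ with $\log M_j=o(j)$, there is an additively sparse set of integers with $M_j$ elements in $[2^j,2^{j+1})$ for all large $j$.
\end{enumerate}
\end{theoremB}

Hence Theorem~A applies to spectra of every subpolynomial growth. In contrast, without an arithmetic hypothesis the formula can fail for very thin spectra.

\begin{theoremC}
For every $\alpha\in(0,1)$ there is an absolutely convergent series \eqref{f} satisfying \eqref{tail}, with $\Lambda\subset\Z$ and $\#(\Lambda\cap[-R,R])=O(\log^2R)$, whose graph has Hausdorff dimension $1$.
\end{theoremC}

Theorems~A and~B give the dimension for Weierstrass functions with several bases.

\begin{corollaryD}
Let $b_1,\dots,b_d>1$ be multiplicatively independent real numbers, which are algebraic if $d\ge2$. For every $\alpha\in(0,1)$ and all real phases $\theta_{n_1,\dots,n_d}$, the graph of
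\[
\sum_{n_1,\dots,n_d\ge0}(b_1^{n_1}\cdots b_d^{n_d})^{-\alpha}\cos\big(2\pi b_1^{n_1}\cdots b_d^{n_d}x+\theta_{n_1,\dots,n_d}\big)
\]
over any bounded interval of positive length has Hausdorff and box dimension $2-\alpha$.
\end{corollaryD}

For $d=1$ this is the theorem of Shen and Iuzhakov, here with one argument for integer, algebraic and transcendental bases. Theorem~A does not contain the results on general profiles $\phi$ quoted above. It also does not cover every Hadamard lacunary spectrum: a sequence with $\xi_{n+1}=3\xi_n+1$ is not additively sparse.

The proof of Theorem~A reduces to showing that the values of $f$ on a typical short interval have nearly maximal entropy. At scales where many small coefficients carry a definite part of the energy, $f$ has an almost independent Gaussian component, and the claim follows easily. If the entropy is deficient, most scales are therefore dominated by boundedly many frequencies. A counting argument then produces many translations that change $f$ only slightly at these scales. By Hochman's inverse theorem \cite{Ho}, the values of the translates carry almost no information beyond the value of $f$. On the other hand, a determinant estimate shows that together they carry full entropy, which is a contradiction.

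Several ideas are borrowed. The use of the inverse theorem to compare nearby maps is modelled on Wu's work on projections \cite{Wu}. The compact group of phases, and translations in it, are used for geometric frequencies by Liu \cite{Liu1}. The passage from entropy to dimension is a form of the local entropy averages of Hochman and Shmerkin \cite{HS}. The Gaussian limit is in the tradition of the central limit theorems of Salem and Zygmund \cite{SZ} and Fukuyama and Petit \cite{FP}. The counting argument is a finite analogue of the existence of asymptotic pairs in systems of positive entropy \cite{BHR}.

\section{Entropy and graphs of functions}\label{sec:ent}

Until the end of Section~\ref{sec:A}, $f$ satisfies the assumptions of Theorem~A. Logarithms are to base $2$, and constants $C$ depend only on $f$ unless we indicate otherwise. Rescaling both axes, we assume that $|\xi|\ge1$ on $\Lambda$ and $\sigma(1)=1$.

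\begin{lemma}\label{upper}
The series \eqref{f} converges absolutely. For every $\eps>0$ we have $|f(x)-f(y)|\le C(\eps)r^{-\eps}\sigma(r)$ whenever $|x-y|\le r\le1$.
\end{lemma}

\begin{proof}
Tuples of positive numbers are non-degenerate, so $\#(\Lambda\cap(0,R])^q\le N_q(qR+1)$ for all $q$. Thus $\Lambda$ has $R^{o(1)}$ elements in $[-R,R]$. By the Cauchy--Schwarz inequality on dyadic blocks and \eqref{reg}, $\sum_{|\xi|>R}|a_\xi|\le CR^{-\alpha_1/2}$. For $R=r^{-2/\alpha_1}$ this is at most $Cr\le C\sigma(r)$. Again by Cauchy--Schwarz, the terms with $|\xi|\le R$ contribute at most $R^{o(1)}\sigma(r)$ to $|f(x)-f(y)|$.
\end{proof}

So the graph over a bounded interval is covered by $O(r^{-2-\eps}\sigma(r))$ squares of side $r$. This gives all the upper bounds in Theorem~A.

We index scales by the size of the increments. For an integer $k\ge0$, called a \emph{level}, let $\ell_k$ be the largest number $2^{-j}$, $j\ge0$, with $\sigma(2^{-j})\le2^{-k}$. By \eqref{reg} and the inequality $\sigma(r/2)\ge\sigma(r)/2$, there is $p\ge1$ such that
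\begin{equation}\label{levels}
2^{-k-1}<\sigma(\ell_k)\le2^{-k},\qquad 2^{-p}\le\ell_{k+1}/\ell_k\le1/2,
\end{equation}
and $2^k\ell_k\to0$ exponentially. Put
\[
c_k(\xi)=2^k|a_\xi|\min(1,|\xi|\ell_k),\qquad \Lambda_k^L=\{\xi\in\Lambda:2^{-L}\le|\xi|\ell_k\le2^L\}.
\]
With $\kappa=2\min(\alpha_1,1-\alpha_2)$ we have
\begin{equation}\label{weights}
\frac14\le\sum_{\xi}c_k(\xi)^2\le1,\qquad\sum_{\xi\notin\Lambda_k^L}c_k(\xi)^2\le C2^{-\kappa L}.
\end{equation}
Indeed, the frequencies above $\Lambda_k^L$ contribute at most $4^k\sigma(2^{-L}\ell_k)^2$. Frequencies below it exist only if $2^L\ell_k<1$, and they contribute at most $4^{k-L}\sigma(2^L\ell_k)^2$. Now apply \eqref{reg}.

Let $\Omega$ be the closure of $\{(e(\xi x))_{\xi\in\Lambda}:x\in\R\}$ in the product of circles. This is a compact group, which we write additively, and we identify $x\in\R$ with its image. For $\xi$ in the additive group generated by $\Lambda$, the function $e(\xi x)$ extends to a character $\chi_\xi$ of $\Omega$, with Haar integral $0$ unless $\xi=0$. The function $f$ extends to $F=\sum a_\xi\chi_\xi$. For $\theta\in\Omega$ define $G_k(\theta)\in C[0,1]$ by
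\[
G_k(\theta)(x)=2^k\big(F(\theta+\ell_kx)-F(\theta)\big).
\]
The coefficient of $\chi_\xi(\theta)$ here has modulus at most $2\pi c_k(\xi)$. We denote by $G_k^L$ the part of this sum with $\xi\in\Lambda_k^L$.

Let $\theta,t,U$ be independent, with $t$ and $U$ uniform on $[0,1)$. Unless stated otherwise, $\theta$ has Haar distribution. Set
\[
Y=F(\theta+t),\qquad t_k=\ell_k\lfloor t/\ell_k\rfloor,\qquad [X]_k=\lfloor2^k(X+U)\rfloor
\]
for a real random variable $X$, and let $\FF_k$ be the $\sigma$-algebra generated by $\theta,U,t_k$. We write $H$ for Shannon entropy and use two standard facts. First, two partitions of the line into intervals of the same length give entropies differing by at most $1$. Secondly,
\begin{equation}\label{close}
H([X]_k\mid[X']_k,U)\le C+\log(1+K)\qquad\text{if }\E|X-X'|\le K2^{-k}.
\end{equation}
In particular, $H([Y]_k\mid\FF_k)\le C$.

For a real function $g\in L^2[0,1]$ and $l\ge1$ let
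\[
\Phi_l(g)=H\big([g(t)]_l\mid[g(t)]_0,U\big)\in[0,l].
\]
This number does not change when a constant is added to $g$. The functional $\Phi_l$ is uniformly continuous on $L^2[0,1]$. To see this, note that the event $[g(t)]_l\ne[g'(t)]_l$ has probability $\pi_0\le2^l\|g-g'\|_2$, and conditioning on its indicator gives $\Phi_l(g)\le\Phi_l(g')+\pi_0l+H(\pi_0,1-\pi_0)$.

The central quantity is
\[
h(k,l)=\E\,\Phi_l(G_k(\theta))=H([Y]_{k+l}\mid[Y]_k,\FF_k).
\]
The chain rule and the inclusion $\FF_k\subset\FF_{k+l}$ give
\begin{equation}\label{super}
h(k,l+l')\ge h(k,l)+h(k+l,l').
\end{equation}
By Fekete's lemma, the numbers $\beta_l=\inf_kh(k,l)/l$ converge to $\beta=\sup_l\beta_l\le1$. Theorem~A will be deduced from the following statement.

\begin{prop}\label{main}
$\beta=1$.
\end{prop}

\section{Moment estimates and the Gaussian case}\label{sec:mom}

Call a tuple in $\Lambda^q$ \emph{minimal} if its sum vanishes and no proper non-empty subsum does. Deleting one entry from a minimal tuple leaves a non-degenerate one. So a given frequency occupies a given position in at most $N_{q-1}$ minimal $q$-tuples, and the Cauchy--Schwarz inequality yields
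\begin{equation}\label{minimal}
\sum_{(\xi_1,\dots,\xi_q)\text{ minimal}}\ \prod_{i=1}^q|b_i(\xi_i)|\le N_{q-1}\|b_1\|_2\|b_2\|_2\prod_{i\ge3}\|b_i\|_\infty
\end{equation}
for any functions $b_i$ on $\Lambda$. Every tuple splits into minimal tuples and, if its sum is not zero, one further non-degenerate tuple.

We call $g=\sum_{\xi\in\Lambda}\hat g(\xi)\chi_\xi$ \emph{admissible} if $\sum|\hat g|<\infty$ and $\sum|\hat g|^2\le1$.

\begin{lemma}\label{var}
Let $K$ be a finite set. For $k\in K$ let $P_k$ be a product of at most $q$ admissible functions, and suppose that each frequency occurs in the factors of $P_k$ for at most $B$ indices $k$. Then
\[
\int_\Omega\Big|\sum_{k\in K}\Big(P_k-\int_\Omega P_k\Big)\Big|^2\le C(q,B)\,\#K.
\]
There is $R_q$ such that, if all the frequencies involved have modulus at least $R_q$, the same bound holds with the outer integral taken over $[0,1]\subset\R$.
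\end{lemma}

\begin{proof}
The covariance of $P_k$ and $P_{k'}$ is a sum of products of coefficients over pairs of tuples whose total sum is zero, while the sum of the first tuple is not. Split such a pair into minimal tuples. There are boundedly many patterns of splitting, and in each of them some minimal tuple has entries from both members of the pair. By \eqref{minimal}, summation over the other minimal tuples gives a bounded factor. In the mixed one, keep one coefficient from each member and bound the remaining coefficients by $1$. Now sum over $k,k'$ and apply \eqref{minimal} with
\[
b_1(\xi)=b_2(\xi)=\sum_{k\in K}\ \sum_{g\text{ a factor of }P_k}\big(|\hat g(\xi)|+|\hat g(-\xi)|\big).
\]
Since $\|b_1\|_2^2\le C(q,B)\#K$, the first claim follows.

Only finitely many non-degenerate tuples of length at most $2q$ have their sum in $[-1,1]$. Hence, for large $R_q$, a sum of at most $2q$ frequencies of modulus at least $R_q$ is either zero or outside $[-1,1]$. Take a probability density $w$ on $\R$ which is bounded below on $[0,1]$ and whose Fourier transform is supported in $[-1,1]$. The integral of our square against $w$ equals its Haar integral, which proves the second claim.
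\end{proof}

For a probability measure $\rho$ on $\Omega$ let
\[
\Delta_k^{L,q}(\rho)=\sup_P\Big|\int P\,d\rho-\int_\Omega P\Big|,
\]
where $P$ runs over the products of at most $q$ admissible functions with spectrum in $\Lambda_k^L$.

\begin{lemma}\label{clt}
Fix $L$. Let $k_i$ be levels and $\rho_i$ probability measures with $\Delta_{k_i}^{L,q}(\rho_i)\to0$ for every $q$. Along a subsequence, the distributions of $G_{k_i}^L$ under $\rho_i$ and under Haar measure converge weakly on $C[0,1]$ to the same limit. This limit is the law of a sum $V+\Gamma$ of independent processes, where $\Gamma$ is centred Gaussian and
\[
\E\big(\Gamma(x)-\Gamma(x')\big)^2=\int|e(\zeta(x-x'))-1|^2\,d\varsigma(\zeta)
\]
for a finite measure $\varsigma$. If $\eta_i\to0$ and $L_0\le L$, then along this subsequence
\begin{equation}\label{dust}
\varsigma\big(\{2^{-L_0}\le|\zeta|\le2^{L_0}\}\big)\ge\limsup_i\sum_{\xi\in\Lambda_{k_i}^{L_0},\ c_{k_i}(\xi)<\eta_i}c_{k_i}(\xi)^2 .
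\end{equation}
\end{lemma}

\begin{proof}
Under either measure $\E\|(G_{k_i}^L)'\|_2^2\le C(L)$, so the distributions are tight and it suffices to consider finite-dimensional ones.

List the positive elements $\xi_{i,1},\xi_{i,2},\dots$ of $\Lambda_{k_i}^L$ so that the numbers $A_{i,n}=2^{k_i}a_{\xi_{i,n}}$ decrease in modulus, and continue both lists with zeros. We have $c_{k_i}(\xi_{i,n})\le|A_{i,n}|\le2^Lc_{k_i}(\xi_{i,n})$ for the elements of $\Lambda_{k_i}^L$, so $\sum_n|A_{i,n}|^2\le4^L$. Pass to a subsequence along which $A_{i,n}\to A_n$ and $\xi_{i,n}\ell_{k_i}\to\zeta_n$ for each $n$, and each fixed finite integer combination of the $\xi_{i,n}$ is eventually zero or eventually non-zero. Then $(\chi_{\xi_{i,n}})_n$ converges in law under Haar measure to a sequence $(Z_n)_n$.

Choose $n_i\to\infty$ so slowly that $\sum_{n\le n_i}|A_{i,n}-A_n|^2\to0$. Let $\Gamma_i$ be the part of $G_{k_i}^L$ with frequencies $\pm\xi_{i,n}$, $n>n_i$. Its coefficients are bounded in $\ell^2$ and tend to zero uniformly. We may assume that the measures $\sum_{n>n_i}\sum_\pm|A_{i,n}|^2\delta_{\pm\xi_{i,n}\ell_{k_i}}$ converge weakly to some $\varsigma$. The terms with $n\le n_i$ and $|A_{i,n}|<2^L\eta_i$ have total square sum tending to zero, which gives \eqref{dust}.

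Let $\omega_i$ be a fixed finite integer combination of the $\xi_{i,n}$, and consider the moment
\[
\int_\Omega\chi_{\omega_i}\,\Gamma_i(x_1)\cdots\Gamma_i(x_q).
\]
It is a sum over $q$-tuples with sum $-\omega_i$. If $\omega_i\ne0$, each tuple has a non-empty non-degenerate part with sum $-\omega_i$. There are boundedly many choices for this part, so by \eqref{minimal} the moment tends to zero. If $\omega_i=0$, then \eqref{minimal} shows that splittings containing a minimal tuple of length at least $3$ contribute $o(1)$. The remaining tuples split into pairs $(\xi,-\xi)$. Those which do so in two ways contain the same $|\xi|$ four times and also contribute $o(1)$. Hence the moment converges to the value given by Wick's formula.

By hypothesis these moments have the same limits under $\rho_i$. A vector with bounded and Gaussian coordinates is determined in law by its moments. Therefore, under either measure and for each $N$, the variables $(\chi_{\xi_{i,n}})_{n\le N}$ and $\Gamma_i$ converge jointly to $(Z_n)_{n\le N}$ and an independent Gaussian process $\Gamma$ as in the statement. Under either measure, the terms with $N<n\le n_i$ have second moment at most $C\sum_{n>N}|A_n|^2+o(1)$. Letting $N\to\infty$ proves the lemma, with $V(x)=\sum_n2\operatorname{Re}\big(A_nZ_n(e(\zeta_nx)-1)\big)$.
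\end{proof}

The first consequence is that small coefficients produce entropy.

\begin{lemma}\label{gauss}
For every $\gamma\in(0,1)$ and every sufficiently large $l$ there is $\eta>0$ such that for all $k$,
\[
\sum_{c_k(\xi)<\eta}c_k(\xi)^2\ge\gamma\quad\Longrightarrow\quad h(k,l)\ge(1-\gamma)l.
\]
\end{lemma}

\begin{proof}
Choose $L_0$ so that the second sum in \eqref{weights} is at most $\gamma/2$. Given $l$, choose $L\ge L_0$ so that $|h(k,l)-\E\Phi_l(G_k^L)|\le1$ for all $k$. Suppose the implication fails for levels $k_i$ and numbers $\eta_i\to0$, and let $g=V+\Gamma$ be the limit from Lemma~\ref{clt}. By \eqref{dust}, $\Gamma(x)-\Gamma(x')$ has variance at least $c(\gamma)|x-x'|^2$ when $|x-x'|\le2^{-L_0-1}$. So if $x,x'$ are independent and uniform on an interval of length $2^{-L_0-1}$, then
\[
\PP\big(|g(x)-g(x')|\le2^{-l}\big)\le C(\gamma)\,l\,2^{-l}.
\]
The entropy of a probability vector $(p_n)$ is at least $-\log\sum p_n^2$. Conditioning on the dyadic interval of length $2^{-L_0-1}$ containing $t$ and using Jensen's inequality, we get $H([g(t)]_l\mid g,U)\ge l-\log l-C(\gamma)$. Also $H([g(t)]_0\mid g,U)\le C$ by \eqref{close}. Hence $\liminf h(k_i,l)\ge l-\log l-C(\gamma)$ along the subsequence, which is a contradiction for large $l$.
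\end{proof}

The second consequence is a law of large numbers over the levels. We write $\E_A$ for expectation conditioned on an event $A$.

\begin{lemma}\label{lln}
Let $\theta$ have either Haar distribution or the uniform distribution on $[0,1]\subset\R$. Let $K$ be a set of $n$ levels and $A$ an event, determined by $(\theta,t)$, with $\PP(A)\ge n^{-1/2}$.
\begin{enumerate}
\item[(a)] Let $g_k=\sum_\xi b_k(\xi)\chi_\xi$, where $|b_k|\le2\pi c_k$ and $b_k$ may depend on $t$. Then $\sum_{k\in K}\E_A|g_k(\theta)|^2\le Cn$. If each $b_k$ vanishes on $\Lambda_k^L$, the sum is at most $C2^{-\kappa L}n+C$.
\item[(b)] For fixed $l$, uniformly in $K$ and $A$,
\[
\sum_{k\in K}\big|\E_A\Phi_l(G_k(\theta+t_k))-h(k,l)\big|=o(n)\qquad\text{as }n\to\infty.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
We apply Lemma~\ref{var} for each fixed $t$, together with the inequality
\begin{equation}\label{cs}
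\E_A|X|\le n^{1/4}(\E|X|^2)^{1/2}.
\end{equation}

(a) The finitely many frequencies with $|\xi|<R_2$ contribute $O(2^k\ell_k)$ to $g_k$, which is square summable in $k$. Split the rest of $g_k$ into parts $g_{k,i}$, $i\in\Z$, according to $2^i\le|\xi|\ell_k<2^{i+1}$. By \eqref{weights}, $\int_\Omega|g_{k,i}|^2\le C2^{-\kappa|i|}$. For fixed $i$ each frequency occurs for at most one $k$, so
\[
\sum_{k\in K}\E_A|g_{k,i}(\theta)|^2\le C2^{-\kappa|i|}(n+n^{3/4}).
\]
Both bounds follow by summing over $i$ with Minkowski's inequality.

(b) Fix $\eps>0$. By (a), \eqref{weights} and the uniform continuity of $\Phi_l$, there is $L$ such that replacing $G_k$ by $G_k^L$ in both expectations changes the sum by at most $\eps n$ for large $n$. By Lemma~\ref{clt}, arguing by contradiction, there are $q$ and $\delta>0$ such that
\[
\Delta_k^{L,q}(\rho)\le\delta\quad\Longrightarrow\quad\Big|\int\Phi_l(G_k^L)\,d\rho-\int_\Omega\Phi_l(G_k^L)\Big|\le\eps .
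\]
Let $\rho_k$ be the law of $\theta+t_k$ given $A$. Discard the boundedly many $k$ for which $\Lambda_k^L$ meets $(-R_q,R_q)$. For the other $k$ choose a product $P_k$ with $\int P_k\,d\rho_k-\int_\Omega P_k$ real and at least $\Delta_k^{L,q}(\rho_k)/2$. Each frequency lies in at most $2L+1$ of the sets $\Lambda_k^L$. Thus Lemma~\ref{var} for the products $P_k(\cdot+t_k)$ and \eqref{cs} give $\sum_k\Delta_k^{L,q}(\rho_k)\le C(q,L)n^{3/4}$. So $\Delta_k^{L,q}(\rho_k)\le\delta$ for all but $o(n)$ levels $k\in K$.
\end{proof}

For $m\le k$ let $\psi_{k,s}^m$ be the entropy of the conditional distribution of $[Y]_{k+s}$ given $\FF_m$ and $[Y]_k$. This is a random variable with values in $[0,s]$.

\begin{lemma}\label{conc}
$\E(\beta s-\psi_{k,s}^m)^+=o(s)$ as $s\to\infty$, uniformly in $m\le k$.
\end{lemma}

\begin{proof}
Fix $\eps>0$ and $l$ with $\beta_l>\beta-\eps$, and let $n=\lfloor s/l\rfloor$. As in \eqref{super},
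\[
\Phi_s(G_k(\theta+t_k))\ge\E\Big(\sum_{i=0}^{n-1}\Phi_l\big(G_{k+il}(\theta+t_{k+il})\big)\ \Big|\ \theta,t_k\Big).
\]
By Lemma~\ref{lln}(b), for large $n$ the event that the sum is less than $(\beta-2\eps)nl$ has probability below $n^{-1/2}$. Hence
\begin{equation}\label{conc1}
\E\big(\beta s-\Phi_s(G_k(\theta))\big)^+=o(s)\qquad\text{uniformly in }k.
\end{equation}

Let $b=\lfloor\sqrt s\rfloor$. Let $\psi'$ be the conditional entropy of $[Y]_{k+s}$ given $[Y]_{k+b}$, computed for the conditional distribution given $(\FF_{k+b},[Y]_k)$. By concavity, $\psi_{k,s}^m\ge\E(\psi'\mid\FF_m,[Y]_k)$. The variable $\psi''=\E(\psi'\mid\FF_{k+b})$ is the same conditional entropy computed given $\FF_{k+b}$ alone. It varies by at most $2$ as $U$ varies, so
\[
\psi''\ge\Phi_{s-b}\big(G_{k+b}(\theta+t_{k+b})\big)-2 .
\]
Let $\pi_0$ be the conditional probability, given $\FF_{k+b}$, of the observed value of $[Y]_k$. Then $\psi''\le\psi'+s(1-\pi_0)$. Finally, $\E(1-\pi_0)$ is the probability that two conditionally independent copies of $Y$ have different values of $[\,\cdot\,]_k$, and averaging over $U$ bounds it by $C2^{-b}$. The lemma now follows from \eqref{conc1}.
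\end{proof}

\section{Hochman's theorem and small translations}\label{sec:hoch}

Let $\DD_i$ be the partition of $\R$ into dyadic intervals of length $2^{-i}$, and let $\mu_D$ be the normalised restriction of a measure $\mu$ to $D$.

\begin{theorem}[Hochman, {\cite[Theorem~2.7]{Ho}}]\label{hochman}
For every $\eps>0$ and integer $s\ge2$ there is $\delta_0>0$ such that the following holds for all large $w$. If $\mu,\nu$ are probability measures on $[0,1]$ and
\[
H(\mu*\nu,\DD_w)<H(\mu,\DD_w)+\delta_0w,
\]
then there are disjoint sets $I,J\subset\{1,\dots,w\}$ with $\#(I\cup J)>(1-\eps)w$ such that:
\begin{enumerate}
\item[(i)] for $i\in I$, the intervals $D\in\DD_i$ with $H(\mu_D,\DD_{i+s})>(1-\eps)s$ have total $\mu$-measure larger than $1-\eps$;
\item[(ii)] for $i\in J$, the intervals $D\in\DD_i$ with $H(\nu_D,\DD_{i+s})<\eps s$ have total $\nu$-measure larger than $1-\eps$.
\end{enumerate}
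\end{theorem}

Let $u(\mu)$ be the sum, over $1\le i\le w$, of the total $\mu$-measures appearing in (i). We have $H(\nu,\DD_w)\le s+s^{-1}\sum_{i=1}^wH(\nu,\DD_{i+s}\mid\DD_i)$. Thus for $\eps\le1/2$ the conclusion of the theorem implies
\begin{equation}\label{hoch2}
H(\nu,\DD_w)\le2u(\mu)+3\eps w+s .
\end{equation}

For $T\in\R$ put $Y^T=F(\theta+t+T)$ and
\[
\sigma_T(r)=\Big(\sum_\xi|a_\xi|^2|e(\xi T)-1|^2\min(1,|\xi|r)^2\Big)^{1/2}.
\]
Note that $\sigma_{T+T'}\le\sigma_T+\sigma_{T'}$. We now show that, on a range of levels where the entropy is nearly minimal, a translation which barely changes $F$ reveals almost no new information.

\begin{prop}\label{rigid}
Suppose $\beta<1$. For every $\eps_0>0$ there is $\delta>0$ with the following property. Let $l\ge1/\delta$ and $h(m,l)\le(\beta+\delta)l$, and suppose that $\sigma_T(\ell_k)\le\delta2^{-k}$ for all but at most $\delta l$ levels $k\in[m,m+l)$. Then
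\[
H([Y^T]_{m+l}\mid[Y]_{m+l},\FF_m)\le\eps_0l.
\]
\end{prop}

\begin{proof}
Take a sequence of triples $(m,l,T)$ satisfying the hypotheses with $\delta\to0$. It suffices to show that the entropy in question is $o(l)$. We have $h(m,l)/l\to\beta$. For a bounded quantity depending on $k$, let $\langle\,\cdot\,\rangle$ denote the upper limit, along the sequence, of its average over $k\in[m,m+l)$. Any $o(l)$ values of $k$ may be ignored. By telescoping, for each fixed $w$,
\begin{equation}\label{avg}
\frac1l\sum_{k=m}^{m+l-1}H([Y]_{k+w}\mid[Y]_k,\FF_m)\to\beta w.
\end{equation}
The same holds for $Y^T$, because Haar measure is invariant under translation.

Fix $\eps<(1-\beta)/2$. By \eqref{avg} and Lemma~\ref{conc}, $\langle\E(\psi_{k,s}^m-\beta s)^+\rangle=o(s)$. So we can fix $s$ with
\begin{equation}\label{porous}
\big\langle\PP(\psi_{k,s}^m>(1-\eps)s)\big\rangle\le\eps .
\end{equation}
Take $\delta_0$ from Theorem~\ref{hochman}, then a large $w$, and then $d$ large in terms of $w$.

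We first show that the digits of $Y$ at level $k$ are almost independent of $t_{k-d}$. Let $e_d(k)=H([Y]_{k+1}\mid[Y]_k,\FF_{k-d})$, which is non-decreasing in $d$. The chain rule gives
\[
d\beta_d\le h(k,d)=\sum_{i<d}e_i(k+i)\le\sum_{i<d}e_d(k+i),\qquad H([Y]_{k+w}\mid[Y]_k,\FF_{k-d})\ge\sum_{i<w}e_d(k+i).
\]
By the first inequality, the average of $e_d$ has lower limit at least $\beta_d$. The second one and \eqref{avg} then bound the conditional mutual information:
\begin{equation}\label{info}
\big\langle I([Y]_{k+w};t_{k-d}\mid[Y]_k,\FF_m)\big\rangle\le(\beta-\beta_d)w .
\end{equation}

Let $X=Y^T-Y$ and $X'=F(\theta+t_{k-d}+T)-F(\theta+t_{k-d})$. The variable $X'$ is $\FF_{k-d}$-measurable. For all but $o(l)$ values of $k$,
\begin{equation}\label{frozen}
\E|X-X'|\le2\pi\sigma_T(\ell_{k-d})\le2^{-k-w}.
\end{equation}
Let $\GG$ be generated by $\FF_m$, $[Y]_k$ and $[X']_k$. Let $\mu$ be the conditional law of the fractional part of $2^k(Y+U)$ given $(\FF_m,[Y]_k)$, and let $\nu$ be the conditional law of the fractional part of $2^k(X'+U)$ given $\GG$.

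Discretise both fractional parts by $\DD_w$. The expected relative entropy of their joint conditional law given $\GG$, with respect to the discretised product $\mu\times\nu$, equals
\[
I([Y]_{k+w};[X']_{k+w}\mid[Y]_k,\FF_m).
\]
By \eqref{info}, its average is as small as we wish when $d$ is large. By Pinsker's inequality, so is the average total variation distance between these two laws. They live on a set of $4^w$ points, so for large $d$,
\[
\big\langle\E H(\mu*\nu,\DD_w)\big\rangle\le\big\langle H([Y]_{k+w}+[X']_{k+w}\mid\GG)\big\rangle+2 .
\]
By \eqref{frozen} and \eqref{close}, replacing $[Y]_{k+w}+[X']_{k+w}$ with $[Y^T]_{k+w}$ changes the entropy by at most $C$, and $H([Y^T]_k\mid\GG)\le C$. Here $C$ does not depend on $w$. Using \eqref{avg} for $Y^T$, we obtain
\[
\big\langle\E H(\mu*\nu,\DD_w)\big\rangle\le\big\langle H([Y^T]_{k+w}\mid[Y^T]_k,\FF_m)\big\rangle+C=\beta w+C .
\]
On the other hand, the average of $\E H(\mu,\DD_w)$ tends to $\beta w$ by \eqref{avg}, and $H(\mu*\nu,\DD_w)\ge H(\mu,\DD_w)-1$ by concavity. By Markov's inequality, the hypothesis of Theorem~\ref{hochman} fails with average probability at most $C/(\delta_0w)$. Moreover, $\E u(\mu)=\sum_{i=1}^w\PP(\psi_{k+i,s}^m>(1-\eps)s)$. Thus \eqref{hoch2} and \eqref{porous} give
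\[
\big\langle H([X']_{k+w}\mid\GG)\big\rangle=\big\langle\E H(\nu,\DD_w)\big\rangle\le5\eps w+s+C/\delta_0 .
\]
By \eqref{frozen} we may replace $X'$ with $X$ at a bounded cost. If $w$ was chosen large enough, it follows that
\[
\big\langle H([X]_{k+w}\mid[X]_k,[Y]_{m+l},\FF_m)\big\rangle\le6\eps w .
\]
Since $H([X]_m\mid\FF_m)\le C$, telescoping gives $H([X]_{m+l}\mid[Y]_{m+l},\FF_m)\le6\eps l+o(l)$. As $Y^T=Y+X$ and $\eps$ is arbitrary, the proof is complete.
\end{proof}

\section{Proof of Theorem~{\rm A}}\label{sec:A}

We need two more lemmas. The first supplies translations to which Proposition~\ref{rigid} applies and which still distinguish many frequencies.

\begin{lemma}\label{transl}
Suppose $\beta<1$. Let $M\ge2$ and $0<\gamma<\min(1/12,1-\beta)$. There are $c>0$ and a sequence of pairs $(m,l)$ with $l\to\infty$ and $h(m,l)/l\to\beta$, for each of which one can find $\xi_1,\dots,\xi_M\in\Lambda$ and real numbers $T_{ii'}$, $i\ne i'$, such that:
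\begin{enumerate}
\item[(i)] $c_m(\xi_i)\ge c$ for all $i$;
\item[(ii)] $\dist((\xi_i-\xi_{i'})T_{ii'},\Z)>\gamma/2$ for all $i\ne i'$;
\item[(iii)] $\max_{i\ne i'}\sigma_{T_{ii'}}(\ell_k)\le7\sqrt\gamma\,2^{-k}$ for all but at most $4\gamma l$ levels $k\in[m,m+l)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $l_0$ so large that Lemma~\ref{gauss} applies and $\beta-\beta_{l_0}<\gamma(1-\gamma-\beta)$, and let $\eta$ be given by that lemma. Put $S_k=\{\xi:c_k(\xi)\ge\eta\}$, and call $k$ \emph{good} if $\sum_{\xi\notin S_k}c_k(\xi)^2<\gamma$. By \eqref{weights}, $\#S_k\le\eta^{-2}$ and $S_k\subset\Lambda_k^L$ for some $L=L(\eta)$, and $S_k\ne\emptyset$ for good $k$.

For large $N$ choose $n$ with $h(n,N)\le N\beta_N+1$. By \eqref{super}, the average of $h(k,l_0)/l_0$ over $k\in[n,n+N)$ is at most $\beta+o(1)$. Each term is at least $\beta_{l_0}$, and it is at least $1-\gamma$ when $k$ is bad. So at most $\gamma N$ of these levels are bad. Let $m'\in[n,n+N]$ minimise the function
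\[
k\mapsto\#\{\text{bad levels in }[n,k)\}-4\gamma(k-n).
\]
Its value at $n+N$ is at most $-3\gamma N$, so $m'\ge n+3N/4$. By minimality, for every $k\in[n,m')$ the proportion of bad levels in $[k,m')$ is at most $4\gamma$. Define
\[
\mathcal B(k)=\{T\in\R:\ \dist(\xi T,\Z)\le\gamma\text{ for all good }k'\in[k,m')\text{ and all }\xi\in S_{k'}\}.
\]

There are at least $N/2$ good levels in $[n,m')$. Select at least $c_1N$ of them at mutual distances at least $2L+4$, where $c_1=c_1(\eta)>0$, and take a positive element of $S_k$ for each selected level. This gives frequencies $\zeta_1<\zeta_2<\cdots$ with consecutive ratios at least $16$. Let $\mathcal T$ be the set of all sums $\sum_j\epsilon_j/(2\zeta_j)$ with $\epsilon_j\in\{0,1\}$. If $j$ is the first index at which the digits of $T,T'\in\mathcal T$ differ, then $\zeta_j(T-T')$ is within $1/30$ of $\pm1/2$. Hence $\#\mathcal T\ge2^{c_1N}$, and
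\begin{equation}\label{distinct}
T-T'\notin\mathcal B(n)\qquad\text{for distinct }T,T'\in\mathcal T.
\end{equation}

Divide the circle into $J=\lceil2/\gamma\rceil$ equal arcs. Choose a small $c_2>0$ and a large integer $B$, both independent of $N$, so that for large $N$
\begin{equation}\label{budget}
J^{\eta^{-2}\lceil c_2N\rceil}J^{M(N/B+1)}\le2^{c_1N/2}.
\end{equation}
We claim that for some $m\in(n,m'-c_2N]$ the sets $S_k$, with $k$ good and $\max(n,m-B)\le k<m$, contain $M$ frequencies whose mutual distances exceed $\gamma/2$ in the pseudometric
\[
d_m(\xi,\xi')=\sup_{T\in\mathcal B(m)}\dist((\xi-\xi')T,\Z).
\]

Suppose not, and start with $m=m'-\lceil c_2N\rceil$. Sort the elements $T\in\mathcal T$ by the arcs containing $\xi T$, for all frequencies $\xi$ in the definition of $\mathcal B(m)$. We obtain a subset, of relative size at least $J^{-\eta^{-2}\lceil c_2N\rceil}$, whose differences lie in $\mathcal B(m)$. By assumption, the frequencies belonging to the good levels among the next $B$ lower ones are within $d_m$-distance $\gamma/2$ of fewer than $M$ centres. Sorting by the arcs for these centres, we pass to a subset of relative size at least $J^{-M}$ whose differences lie in $\mathcal B(\max(n,m-B))$. Repeat this until we reach $n$. By \eqref{budget}, at least two elements remain, contrary to \eqref{distinct}. This proves the claim.

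Take $m$ and $\xi_1,\dots,\xi_M$ from the claim, choose $T_{ii'}\in\mathcal B(m)$ satisfying (ii), and put $l=m'-m\ge c_2N$. By \eqref{levels}, (i) holds with $c=\eta2^{-pB}$. For good $k\in[m,m')$ and $T\in\mathcal B(m)$,
\[
4^k\sigma_T(\ell_k)^2=\sum_\xi c_k(\xi)^2|e(\xi T)-1|^2\le4\gamma+4\pi^2\gamma^2\le49\gamma,
\]
which gives (iii). Finally, by \eqref{super},
\[
l\beta_l\le h(m,l)\le h(n,N)-h(n,m-n)-h(m',n+N-m')\le\beta l+o(N),
\]
so $h(m,l)/l\to\beta$ as $N\to\infty$.
\end{proof}

The second lemma says that sufficiently many linearly independent series with spectrum in $\Lambda$ jointly have at least the entropy we want. For $\mathbf F=\sum_{\xi\in\Lambda}\vv_\xi\chi_\xi$ with $\vv_\xi\in\mathbb C^M$ and $\sum|\vv_\xi|<\infty$, define the Hermitian matrices
\[
Q_j=\sum_\xi\min(1,|\xi|2^{-j})^2\,\vv_\xi\vv_\xi^*.
\]
Write $t^{(j)}=2^{-j}\lfloor2^jt\rfloor$.

\begin{lemma}\label{decode}
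For every $\eps>0$ there are $M\ge2$ and $W$ with the following property. Suppose that $0\le j_0<j_1$, $Q_{j_0}\ge r_0^2\Id$ and $Q_{j_1}\le r_1^2\Id$, where $r_0,r_1>0$. Let $z$ be obtained by rounding the $2M$ real coordinates of $\mathbf F(\theta+t)$ down to multiples of $r_1$. Then
\[
H(z\mid\theta,t^{(j_0)})\ge\log(r_0/r_1)-\eps(j_1-j_0)-W .
\]
\end{lemma}

\begin{proof}
Let $W$ be large, $b=\lceil\sqrt W\rceil$, and $M$ large in terms of $W$. Put $R_j=Q_j+r_1^2\Id$ and $\phi_j=(2M)^{-1}\log\det R_j$. Since $R_j\le R_{j-1}\le4R_j$, we have $0\le\phi_{j-1}-\phi_j\le1$. By hypothesis, $\phi_{j_0}-\phi_{j_1}\ge\log(r_0/r_1)-1/2$. We shall prove that for every $j$,
\begin{equation}\label{window}
I(z;t^{(j+W)}\mid\theta,t^{(j)})\ge\phi_j-\phi_{j+W}-C\sqrt W .
\end{equation}
The lemma follows by adding these inequalities over consecutive windows of length $W$ in $[j_0,j_1]$, once $C/\sqrt W\le\eps$.

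Fix $j$, let $R=R_{j+W}$, and use the norm $\|y\|^2=y^*R^{-1}y$ on $\mathbb C^M$. For $j<i\le j+W$ put
\[
S_i=\sum_{|\xi|\le2^i}(\xi2^{-i})^2\,\vv_\xi\vv_\xi^*,\qquad D_i=R_{i-1}-R_i .
\]
Comparing the weights, we see that $0\le D_i\le3S_i$. Call $i$ \emph{active} if $\tr(R^{-1}S_i)\ge16^bM$, and let $a$ be the number of active indices. For $D\ge0$, the difference $\log\det(P+D)-\log\det P$ is non-increasing in the positive definite matrix $P$. Since $R_i=R+\sum_{i'>i}D_{i'}$, we get
\[
\sum_{i\text{ inactive}}(\phi_{i-1}-\phi_i)\le\frac1{2M}\log\frac{\det(R+\sum_{i\text{ inactive}}D_i)}{\det R}\le\frac12\log(1+3W16^b).
\]
The last step is the inequality between the arithmetic and geometric means. Therefore
\begin{equation}\label{active}
a\ge\phi_j-\phi_{j+W}-C\sqrt W .
\end{equation}

Call a distance $u$ \emph{forbidden} if $2^{-i-b}\le u\le2^{-i-1}$ for some active $i$. For such $u$ let $\mathbf y_\xi=(e(\xi u)-1)R^{-1/2}\vv_\xi$ and $\Sigma=\sum\mathbf y_\xi\mathbf y_\xi^*$. We have $|e(x)-1|\ge4|x|$ for $|x|\le1/2$, and $Q_j\le4^WR$. Hence
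\[
\tr\Sigma\ge16\cdot4^{-b}\tr(R^{-1}S_i)\ge16\cdot4^bM,\qquad \Sigma\le4\pi^24^W\Id .
\]
The variable
\[
\|\mathbf F(\theta+u)-\mathbf F(\theta)\|^2=\sum_{\xi,\xi'}(\mathbf y_{\xi'}^*\mathbf y_\xi)\,\chi_{\xi-\xi'}(\theta)
\]
has mean $\tr\Sigma$. A non-zero difference $\xi-\xi'$ occurs at most $N_2$ times, so its variance is at most $N_2\tr(\Sigma^2)\le C4^W\tr\Sigma$. By Chebyshev's inequality it exceeds $8\cdot4^bM$, except with probability $C4^W/M$.

Given $t^{(j)}$, there are $2^W$ possible values $\tau$ of $t^{(j+W)}$. Call $\tau$ a \emph{candidate} if $\|\mathbf F(\theta+\tau)-z\|^2\le2\cdot4^bM$. By the preceding estimate and a union bound, no two candidates are at a forbidden distance, except with probability $C16^W/M$. We choose $M$ so that this is at most $1/W$. Moreover,
\[
\|\mathbf F(\theta+t)-z\|^2\le2M,\qquad\E\|\mathbf F(\theta+t)-\mathbf F(\theta+t^{(j+W)})\|^2\le4\pi^2\tr(R^{-1}Q_{j+W})\le4\pi^2M .
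\]
So the true value $t^{(j+W)}$ is a candidate, except with probability $C4^{-b}$.

It remains to count a set of candidates without forbidden distances. The union of the intervals $[i+1,i+b]$ over active $i$ lies in $[j,j+W+b]$, has length at least $a$, and has $O(\sqrt W)$ components. Let $[x,y]$ be a component. Two candidates in the same element of $\DD_x$ are less than $2^{-y}$ apart, so the candidates in that element meet at most two elements of $\DD_y$. Outside the components, each dyadic step at most doubles the number of occupied intervals. Thus there are at most $2^{W-a+C\sqrt W}$ candidates.

The set of candidates is determined by $z,\theta,t^{(j)}$, and the exceptional events contribute $O(1)$ to the entropy. Hence $H(t^{(j+W)}\mid z,\theta,t^{(j)})\le W-a+C\sqrt W$. Together with \eqref{active}, this gives \eqref{window}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{main}]
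Suppose $\beta<1$ and let $\eps=(1-\beta)/(p+2)$. Take $M$ from Lemma~\ref{decode}, then $\delta$ from Proposition~\ref{rigid} for $\eps_0=\eps/(M2^M)$. Apply Lemma~\ref{transl} with $\gamma$ so small that $7M\sqrt\gamma\le\delta$. Below, the terms $O(1)$ do not depend on the pair $(m,l)$.

Let $\tau_T$ denote the operator of translation by $T$, and define $\mathbf F=(F_1,\dots,F_M)$ by
\[
F_i=\prod_{i'\ne i}\big(\tau_{T_{ii'}}-e(\xi_{i'}T_{ii'})\big)F .
\]
The operator defining $F_i$ multiplies each coefficient by a number of modulus at most $2^M$. This number vanishes at $\xi_{i'}$ for $i'\ne i$, and by (ii) it has modulus at least $\gamma^M$ at $\xi_i$. So $\vv_{\xi_i}$ is a multiple of the $i$th basis vector. With $2^{-j_0}=\ell_m$ and $2^{-j_1}=\ell_{m+l}$, property (i) and \eqref{levels} give
\[
Q_{j_0}\ge(c\gamma^M2^{-m})^2\Id,\qquad Q_{j_1}\le M4^M4^{-m-l}\Id,\qquad j_1-j_0\le pl.
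\]
By Lemma~\ref{decode}, the corresponding variable $z$ satisfies
\[
H(z\mid\FF_m)\ge(1-p\eps)l-O(1).
\]

On the other hand, the $F_i(\theta+t)$ are linear combinations, with bounded coefficients, of at most $M2^M$ variables $Y^T$ in all. Each such $T$ is a sum of fewer than $M$ of the numbers $T_{ii'}$. By (iii), Proposition~\ref{rigid} applies to each $T$ when $l$ is large. The variables $[Y^T]_{m+l}$ and $U$ determine $z$ up to $O(1)$ choices. Therefore
\[
H(z\mid\FF_m)\le H([Y]_{m+l}\mid\FF_m)+M2^M\eps_0l+O(1)\le(\beta+\eps)l+o(l).
\]
Letting $l\to\infty$ gives $1-\beta\le(p+1)\eps$, a contradiction.
\end{proof}

Now we return from the group $\Omega$ to the function $f$ itself.

\begin{proof}[Proof of Theorem~{\rm A}]
By Lemma~\ref{upper}, only the lower bounds remain. Let $\theta$ be uniform on $[0,1]\subset\R$, so that $Y=f(\theta+t)$. Fix $\gamma\in(0,1-\alpha)$, a large integer $s$, and $b=\gamma s/2$.

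Let $m$ be a level and $K=\{m,m+s,\dots,m+(n-1)s\}$. Let $\nu$ be the conditional law of $Y$ given $(\theta,t_m)$, and write $B(y,r)=[y-r,y+r]$. For $k\in K$ put
\[
E_k=\{y\in\supp\nu:\ \nu(B(y,2^{-k-s}))\ge2^{-(1-\gamma)s}\nu(B(y,2^{-k}))\}.
\]
Let $A$ be the event that $Y\in E_k$ for more than $\gamma n$ levels $k\in K$. We claim that, if $s$ is large enough,
\begin{equation}\label{PA}
\PP(A)<n^{-1/2}\qquad\text{for all large }n,\text{ uniformly in }m.
\end{equation}

Consider points of $E_k$ which lie in an interval of length $2^{-k-1}$ and are more than $2^{1-k-s}$ apart. Their small balls are disjoint and lie in the large ball around any one of them. Comparing with the small ball of least measure, we see that there are at most $2^{(1-\gamma)s}$ such points. So the closed $2^{b+1-k-s}$-neighbourhood $E_k'$ of $E_k$ meets at most $C2^{(1-\gamma/2)s}$ cells of $[\,\cdot\,]_{k+s}$ inside each cell of $[\,\cdot\,]_k$. Writing $\pi_k=\PP(Y\in E_k'\mid\theta,t_k)$ and conditioning on whether $Y\in E_k'$, we get
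\[
\Phi_s(G_k(\theta+t_k))\le1+s-\pi_k(\gamma s/2-C).
\]
For large $s$ this gives
\begin{equation}\label{pik}
\pi_k\le\frac3{\gamma s}\big(s+1-\Phi_s(G_k(\theta+t_k))\big).
\end{equation}

Define the events
\[
A_k=\{\dist(f(\theta+t_{k+s}),E_k)\le2^{b-k-s}\},\qquad A_k'=\{|Y-f(\theta+t_{k+s})|>2^{b-k-s}\}.
\]
Then $\{Y\in E_k\}\subset A_k\cup A_k'$ and $A_k\subset\{Y\in E_k'\}\cup A_k'$. Consequently
\begin{equation}\label{split}
\mathbf 1_{E_k}(Y)\le\big(\mathbf 1_{A_k}-\PP(A_k\mid\theta,t_k)\big)+\big(\mathbf 1_{A_k'}+\PP(A_k'\mid\theta,t_k)\big)+\pi_k .
\end{equation}
Suppose that $\PP(A)\ge n^{-1/2}$. Sum \eqref{split} over $k\in K$ and apply $\E_A$. The terms in the first bracket are martingale differences, so by \eqref{cs} they contribute at most $n^{3/4}$. For the second bracket, use $\mathbf 1_{A_k'}\le4^{-b}|2^{k+s}(Y-f(\theta+t_{k+s}))|^2$ and note that the conditional expectation of this square is an average of squares of the same form. By Lemma~\ref{lln}(a), the contribution is at most $C4^{-b}n$. The last term is bounded by \eqref{pik} and Lemma~\ref{lln}(b). Altogether,
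\[
\gamma\le C2^{-\gamma s}+\frac3\gamma\Big(1-\beta_s+\frac1s\Big)+o(1)\qquad\text{as }n\to\infty .
\]
By Proposition~\ref{main}, this is false for a suitable $s$ and all large $n$. This proves \eqref{PA}.

Outside $A$ we have $\nu(B(Y,2^{-m-ns}))\le2^{-(1-\gamma)^2ns}$ almost surely. So for integers $m<m'$, except with probability $C(\gamma)(m'-m)^{-1/2}$,
\begin{equation}\label{ball}
\nu(B(Y,2^{-m'}))\le C(\gamma)\,2^{-(1-\gamma)^2(m'-m)}.
\end{equation}

Let $\mu_\theta$ be the image of Lebesgue measure on $[0,1)$ under $t\mapsto(t,f(\theta+t))$. Given $r=2^{-m'}$, take the largest $m$ with $\ell_m\ge r$. Then $\ell_m\le2^pr$. For small $r$ we have $2^{-m}\ge\sigma(r)\ge r^{\alpha+\gamma}$, that is, $m'-m\ge(1-\alpha-\gamma)m'$. When \eqref{ball} holds, the dyadic square of side $r$ containing $(t,Y)$ has $\mu_\theta$-measure at most
\[
\ell_m\,\nu(B(Y,r))\le C(\gamma)\,r^{1+(1-\gamma)^2(1-\alpha-\gamma)}.
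\]
The exceptional probabilities are summable along $m'=\lfloor(1+\gamma)^i\rfloor$. Apply the Borel--Cantelli lemma, use monotonicity between these scales, and let $\gamma\to0$ along a sequence. We find that for almost every $\theta\in[0,1]$, the lower local dimension of $\mu_\theta$, computed with dyadic squares, is at least $2-\alpha$ almost everywhere. By the mass distribution principle, every set of positive $\mu_\theta$-measure has Hausdorff dimension at least $2-\alpha$.

Taking $m=0$ in \eqref{ball} shows in the same way that, for almost every $\theta$, the law of $f(\theta+t)$ vanishes on all sets of dimension less than $1$.

A translation of $f$ changes only the arguments of its coefficients. So, given a set $E$ of positive measure, we may assume that $E\cap[\theta,\theta+1)$ has positive measure for a set of $\theta\in[0,1]$ of positive measure. Then $\dim_H\graph f|_E\ge2-\alpha$ and $\dim_Hf(E)=1$.
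\end{proof}

\section{Proofs of Theorems~{\rm B} and~{\rm C}}\label{sec:BC}

We use two results on sums of elements of a finitely generated subgroup $\Gamma$ of $\mathbb C^*$.

\begin{theorem}[Evertse, Schlickewei and Schmidt, {\cite[Theorem~1.1]{ESS}}]\label{ess}
The number of non-degenerate tuples in $\Gamma^q$ with a given non-zero sum is bounded in terms of $q$ and the rank of $\Gamma$.
\end{theorem}

\begin{theorem}[Evertse, see {\cite[Theorem~2]{Ev}}]\label{ev}
Suppose $\Gamma$ consists of algebraic numbers, and let $\mathcal H$ be the multiplicative Weil height. For every $q$ and $\eps>0$ there is $c>0$ such that all non-degenerate tuples in $\Gamma^q$ satisfy
\[
|x_1+\dots+x_q|\ge c\,\max_i|x_i|\,\big(\max_i\mathcal H(x_i)\big)^{-\eps}.
\]
\end{theorem}

\begin{proof}[Proof of Theorem~{\rm B}]
A symmetric set $\Lambda$ is additively sparse provided that, for every $q$:
\begin{enumerate}
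\item[(i)] the number of non-degenerate $q$-tuples with a given sum is bounded;
\item[(ii)] only finitely many non-degenerate $q$-tuples have their sum in $[-2,2]$.
\end{enumerate}
Indeed, if two sums of $q$ frequencies lie in $[u-1,u+1]$, their difference is a sum of $2q$ frequencies lying in $[-2,2]$. After deleting vanishing subsums, (ii) shows that this difference belongs to a finite set independent of $u$. Now apply (i).

In cases (a) and (b), condition (i) follows from Theorem~\ref{ess}. In case (a) the generators exceed $1$, so the semigroup is locally finite and its elements satisfy $\mathcal H(x)\le x^C$. Thus (ii) follows from Theorem~\ref{ev}, whether or not $1$ is included in the semigroup.

In case (b), suppose (ii) fails. Take infinitely many non-degenerate $q$-tuples with sum in $[-2,2]$, and divide each by the largest modulus of its entries, which tends to infinity. Along a subsequence, each entry is constant or tends to zero, and at least one is constant. The constant entries have sum zero, contrary to non-degeneracy.

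For (c), put $M_j'=\sum_{i\le j}M_i=2^{o(j)}$. Choose non-decreasing integers $q_j\to\infty$ with $q_j\ge1$ and $q_j(2M_j'+1)^{q_j}<2^j$ for $j\ge j_0$. For $j=j_0,j_0+1,\dots$, pick $M_j$ integers in $[2^j,2^{j+1})$ one at a time. We require that none of the first $q_j$ positive multiples of a new integer be a signed sum of at most $q_j$ earlier ones. This excludes fewer than $2^j$ integers, so the choice is possible.

Fix $q$, and call an element \emph{late} if it was picked at a stage with $q_j\ge2q$. In a vanishing signed sum of at most $2q$ elements, every late element has net coefficient zero. Otherwise the last picked element with non-zero net coefficient would violate the construction. Hence two non-degenerate $q$-tuples with the same sum have the same late entries, up to order. Only finitely many elements are not late, so (i) holds. For sets of integers, (i) implies (ii).
\end{proof}

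\begin{proof}[Proof of Theorem~{\rm C}]
Let $n_i=i!$. For $i\ge3$ and $n_i\le k<n_{i+1}$, put $v_k(x)=\cos^{4k}(\pi x)$ if $i$ is even and $v_k(x)=\sin^{4k}(\pi x)$ if $i$ is odd. These are trigonometric polynomials of degree $2k$ with $\|v_k\|_2\ge ck^{-1/4}$. Define
\[
f(x)=\sum_{k\ge6}2^{-\alpha k}\,\frac{v_k(x)}{\|v_k\|_2}\cos(2\pi2^kx).
\]
The $k$th term has its spectrum in $\pm2^k+[-2k,2k]$ and squared $L^2$ norm $4^{-\alpha k}/2$. These spectra are disjoint. This gives absolute convergence, \eqref{tail} and the bound on the number of frequencies.

Let $I$ be an interval on which $\cos^2(\pi x)\le1/2$, and let $i$ be even. For $n_i\le k<n_{i+1}$ we have $|v_k|+|v_k'|\le Ck4^{-k}$ on $I$. So the sum of the terms with $k<n_{i+1}$ has Lipschitz constant at most $C2^{n_i}$ on $I$. The remaining terms add up to at most $Cr_i$, where $r_i=2^{-\alpha n_{i+1}/2}$. Thus $\graph f|_I$ is covered by $C2^{n_i}/r_i=r_i^{-1-o(1)}$ squares of side $r_i$, and it has Hausdorff dimension $1$. Using odd $i$, we get the same conclusion on intervals where $\sin^2(\pi x)\le1/2$. Countably many intervals of these two kinds cover the line.
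\end{proof}

\begin{proof}[Proof of Corollary~{\rm D}]
The spectrum is additively sparse by Theorem~B. For $R\ge2$, the number of frequencies in $[R,b_1R)$ equals the number of tuples $(n_2,\dots,n_d)$ with $b_2^{n_2}\cdots b_d^{n_d}<b_1R$, which is comparable to $(\log R)^{d-1}$. Hence
\[
\sigma(r)^2\asymp r^{2\alpha}\big(\log(2/r)\big)^{d-1}\qquad\text{for }0<r\le1 .
\]
So the series is regular and $\log\sigma(r)/\log r\to\alpha$, and Theorem~A applies.
\end{proof}

\end{document}
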